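\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem*{Questionx}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem*{Propositionx}{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem*{Corollaryx}{Corollary}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Ig}{{\rm Ig}}

\begin{document}

\title{Unirational Kuga--Sato varieties}
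\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We classify the groups $\Gamma_0(N)$, $\Gamma_1(N)$ and $\Gamma(N)$ all of whose Kuga--Sato
 varieties are unirational in a characteristic $p\nmid N$.
 There are twelve cases, and Frobenius slopes are the only obstruction.
\end{abstract}

\maketitle

\section*{Introduction}

In positive characteristic, a unirational variety can have non-negative Kodaira dimension.
Over a finite field, Frobenius slopes provide a substitute for this invariant:
the eigenvalues of Frobenius on the higher cohomology of a smooth unirational variety over $\FF_q$
are divisible by $q$, see \cite{Ekedahl} and \cite{Sawin}.
Shioda \cite{Shioda} conjectured a converse for simply connected surfaces.
His conjecture fails in general \cite{Church}, and one would like to know for which natural
classes of varieties a converse does hold.

Here, we study Kuga--Sato varieties.
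Let $\Gamma$ be one of the groups $\Gamma_0(N)$, $\Gamma_1(N)$, $\Gamma(N)$, and let $W_n(\Gamma)$ be
the coarse moduli space of elliptic curves with a $\Gamma$-structure and $n$ points.
For example, $W_n(\Gamma(1))$ is birational to $M_{1,n+1}$, and so has non-negative Kodaira dimension
in characteristic zero once $n\geq10$ \cite{BF}.
The cohomology of $W_n(\Gamma)$ contains Deligne's Galois representation $V_n(\Gamma)$
attached to the cusp forms of weight $n+2$ \cite{Deligne}.

Using ordinary cusp forms, Sawin \cite{Sawin} proved that $M_{1,n}$ is not uniruled
in characteristic $p$ if $n\geq p\geq11$.
He noted that there are no such forms of level one for $p\leq7$, and that a
higher-dimensional version of Shioda's conjecture would then predict unirationality for all $n$,
see \cite[Question 3.3]{Sawin} and the discussion following it.
At arbitrary level, the problem reads as follows.

\begin{Questionx}
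 For which $p$ and $\Gamma$ are all $W_n(\Gamma)$ unirational over $\overline{\FF}_p$?
 Is there any obstruction besides the slopes?
\end{Questionx}

Our main result answers both parts.

\begin{Theoremx}
 Let $p\nmid N$. Over $\overline{\FF}_p$, these conditions are equivalent:
 \begin{enumerate}
  \item $W_n(\Gamma)$ is unirational for all $n$.
  \item $W_n(\Gamma)$ is uniruled for infinitely many $n$.
  \item $V_n(\Gamma)$ has slopes $\geq1$ for all $n\geq0$.
  \item The pair $(p,\Gamma)$ occurs in the table
  $$\begin{array}{c|l}
    p & \Gamma\\
    \hline
    7 & \Gamma(1)\\
    5 & \Gamma(1),\ \Gamma_0(2)\\
    3 & \Gamma(1),\ \Gamma_0(2),\ \Gamma_0(4),\ \Gamma(2)\\
    2 & \Gamma(1),\ \Gamma_0(3),\ \Gamma_0(5),\ \Gamma_0(9),\ \Gamma_1(3)
  \end{array}$$
 \end{enumerate}
\end{Theoremx}

Note that $\Gamma_1(2)=\Gamma_0(2)$.
The case $N=1$ is the one Sawin asked about:
the spaces $M_{1,n}$ are all unirational precisely for $p\leq7$.
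At level one, every failure is explained by an ordinary form.
This is no longer so at higher level, where fractional slopes intervene.

\begin{Propositionx}
 Let $p=2$ and let $\Gamma$ be $\Gamma(3)$ or $\Gamma_1(5)$.
 Then no $V_n(\Gamma)$ has a slope equal to zero, and yet $W_n(\Gamma)$ is not uniruled for $n\geq3$.
\end{Propositionx}

Our methods also apply to the Igusa curves, whose level is a power of $p$.

\begin{Corollaryx}
 For $p^e\geq3$, the fiber powers of the universal elliptic curve over $\Ig(p^e)$ are all unirational
 if and only if $p^e\leq9$.
\end{Corollaryx}

To construct parametrizations, we choose a coordinate $t$ on the base whose pole is the only
supersingular point, and look for new sections over the covers $z^p-z=\sigma t$.
Fiber products of such covers are again affine lines.
Thus, one section that moves with $\sigma$ yields arbitrarily many that move independently.
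For $p\leq3$ we write down such a section.
For $p=5$ and $p=7$ we obtain it from Artin's results \cite{Artin} on supersingular surfaces.

Our theorem is about the whole tower.
Outside the table it does not determine the largest $n$ for which $W_n(\Gamma)$ is unirational,
and we do not address Sawin's second question, which concerns $M_g$.
\medskip

The sections have the following content.
In Section \ref{sec:slopes} we find a slope less than $1$ for every pair outside the table.
In Section \ref{sec:covers} we prove a unirationality criterion for fiber powers.
In Section \ref{sec:supersingular} we show that two families of elliptic surfaces in characteristics
$7$ and $5$ have maximal Picard number.
In Section \ref{sec:cases} we verify the criterion and finish the proofs.

\section{Slopes}
\label{sec:slopes}

This section is devoted to the implications (2) $\Rightarrow$ (3) $\Rightarrow$ (4) of the main theorem.
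Throughout, $k=\overline{\FF}_p$ and $\ell\neq p$ is a prime.

Choose a multiple $M\geq3$ of $N$ that is prime to $p$, and a field $\FF_q$ containing the $M$-th roots of unity.
Let $j:Y(M)\hookrightarrow X(M)$ be the geometrically connected modular curve of full level $M$ over $\FF_q$
together with its compactification, and let $\pi:\cE\to Y(M)$ be the universal curve.
The group $H=\Gamma/\Gamma(M)$ acts on the fiber powers $\cE^n$, and we have
$$
 W_n(\Gamma)=\cE^n/H,\qquad X_\Gamma=X(M)/H.
$$
We denote by $\cV_n$ the sheaf of $H$-invariants in the direct image of $j_*\Sym^nR^1\pi_*\QQ_\ell$
on $X_\Gamma$, so that
$$
 V_n(\Gamma)\,=\,H^1(X_{\Gamma,k},\cV_n)\,=\,H^1(X(M)_k,\,j_*\Sym^nR^1\pi_*\QQ_\ell)^H .
$$
For $n\geq1$ this is the only non-zero cohomology group that $\cV_n$ can have, since the geometric monodromy is open
in ${\rm SL}_2(\ZZ_\ell)$.
We say that $V_n(\Gamma)$ has \emph{slopes $\geq1$} if each eigenvalue of geometric Frobenius is $q$ times
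an algebraic integer.
This does not depend on $M$ or $q$.

The following is Sawin's argument from \cite[Section 2]{Sawin}, with level structure.

\begin{Proposition}
 \label{obstruction}
 If $W_m(\Gamma)$ is uniruled and $m\geq2$, then $V_n(\Gamma)$ has slopes $\geq1$ for $0\leq n\leq m$.
\end{Proposition}

\begin{proof}
By \cite[Corollary 1.7]{Sawin}, if a $d$-dimensional variety over $\FF_q$ is uniruled over $k$, then
the Frobenius eigenvalues on its $H^d_c$ divide $q^{d-1}$.

For $n\geq1$, the general fiber of $W_{n+1}(\Gamma)\to W_n(\Gamma)$ is an elliptic curve.
Hence $W_n(\Gamma)$ is uniruled for $1\leq n\leq m$.
By Poincar\'e duality on $\cE^n$, the eigenvalues on $H^{n+1}(\cE^n_k,\QQ_\ell)^H$ are then divisible by $q$.
This space contains $V_n(\Gamma)$, by the K\"unneth formula and the Leray spectral sequence over the affine
curve $Y(M)$.

For $n=0$ we show that $X_\Gamma$ has genus zero.
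Otherwise, all rational curves on $W_2(\Gamma)$ are vertical, and a general fiber of
$W_2(\Gamma)\to X_\Gamma$ is uniruled.
Such a fiber is $E^2$ or $E^2/\pm1$, with $E$ ordinary.
Its $H^2$ has the eigenvalue $\beta^2$, where $\beta$ is the non-unit root of Frobenius of $E$.
This contradicts the result quoted above.
\end{proof}

Next, we bound the number of supersingular points by reducing an $L$-function modulo $p$.

\begin{Proposition}
 \label{one point}
 If all $V_n(\Gamma)$ have slopes $\geq1$, then $X_\Gamma$ has genus zero and exactly one supersingular point.
\end{Proposition}

\begin{proof}
The eigenvalues on $V_0(\Gamma)$ have absolute value $\sqrt q$, so that the genus is zero.
We enlarge $\FF_q$ until the supersingular points are rational, and call their number $s$.
Put $n=12(p-1)$, and fix a prime $\mathfrak p$ over $p$ in the ring of algebraic integers of $\overline{\QQ}_\ell$.
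The trace formula gives
$$
 \det(1-TF\mid V_n(\Gamma))\,=\,\prod_{x}\det(1-T^{\deg x}F_x\mid\cV_{n,\bar x})^{-1},
$$
where $x$ runs through the closed points of $X_\Gamma$.

At a cusp, the determinant on the right is $1-T^{\deg x}$.
At any other point, the stalk consists of the invariants in $\Sym^nH^1(E)$ under the automorphisms of
the corresponding curve $E$ with level structure, and $F_x$ is induced by a Frobenius endomorphism of $E$.
If $E$ is supersingular, all eigenvalues vanish modulo $\mathfrak p$.
If $E$ is ordinary, then its automorphisms commute with Frobenius and have order dividing $12$.
Thus, they fix the eigenline for $\alpha^n$, where $\alpha$ is the unit root.
As $\alpha$ reduces to an element of $\FF_p^\times$, the determinant is congruent to $1-T^{\deg x}$.

So the product is congruent to the zeta function of $\PP^1$ with $s$ rational points removed:
\begin{equation}
 \label{congruence}
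 \det(1-TF\mid V_n(\Gamma))\,\equiv\,(1-T)^{s-1}\pmod{\mathfrak p}.
\end{equation}
There is a unit eigenvalue unless $s=1$.
\end{proof}

This leaves finitely many pairs, which we inspect one by one.

\begin{Theorem}
 \label{necessity}
 If all $V_n(\Gamma)$ have slopes $\geq1$, then $(p,\Gamma)$ occurs in the table of the introduction.
\end{Theorem}

\begin{proof}
By Proposition \ref{one point} there is only one supersingular elliptic curve $E$ over $k$.
Thus $p=2,3,5,7,13$, and $\Aut(E)/\pm1$ has order $12,6,3,2,1$, respectively.
This group must act transitively on the $\Gamma$-structures on $E$ up to sign.
Hence its order is divisible by the degree of $X_\Gamma$ over the $j$-line.
By the usual index formulas, the only pairs outside our table with this divisibility are
$$
 (2,\Gamma_0(11)),\ \ (3,\Gamma_0(5)),\ \ (13,\Gamma(1)),\ \ (2,\Gamma(3)),\ \ (2,\Gamma_1(5)),\ \ (3,\Gamma_1(4)).
$$

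The curve $X_0(11)$ has genus one.
For $p=3$, an automorphism of order $4$ of $E$ fixes a line in $E[5]$, and so the action on
the six lines is not transitive.
For $p=13$, the trace of Frobenius on $V_{10}(\Gamma(1))$ over $\FF_{13}$ is Ramanujan's
$\tau(13)=-577738$ by \cite{Deligne}, which is prime to $13$.

The last three moduli problems are representable, of genus zero, and we may assume that they have a single supersingular point.
We take $M=N$, and $q$ as in the table below.
Then all cusps are rational.
For odd $n$, the trace of $F_x$ on $\cV_n$ is $1$ at a regular cusp, and $0$ at the irregular cusp of $X_1(4)$.
If $a_x$ denotes the trace on $\cV_1$, the trace on $\cV_n$ is therefore congruent to $a_x^n$ modulo $q$
for all $x\in X_\Gamma(\FF_q)$.
We claim that the $a_x$ are as follows.
$$\begin{array}{lcclrlc}
  \Gamma & q & n & \mbox{cusps} & \mbox{supersing.} & \mbox{ordinary} & \sum a_x^n \bmod q\\
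  \hline
  \Gamma(3)   & 16 & 3 & 4\times1     & 8  & 12\times(-1)            & 8\\
  \Gamma_1(5) & 16 & 3 & 4\times1     & -8 & 8\times(-3),\ 4\times7  & 8\\
  \Gamma_1(4) & 9  & 5 & 2\times1,\ 0 & -6 & 4\times2,\ 2\times(-2)  & 3
\end{array}$$
Indeed, away from the cusps we have $|a_x|\leq2\sqrt q$, and $q+1-a_x$ is divisible by $9$, $5$, $4$,
respectively.
This leaves only the listed values at the ordinary points.
It also determines the supersingular values over $\FF_{16}$, which are divisible by $4$.
The supersingular point of $Y_1(4)$ is defined over $\FF_3$, where its trace is $0$, and so its trace
over $\FF_9$ is $-6$.
In all three cases the universal curve has a conductor of degree $4$, whence $V_1(\Gamma)=0$ and $\sum a_x=0$.
Together with $\#X_\Gamma(\FF_q)=q+1$, this gives the multiplicities.

By the last column, the trace of Frobenius on $V_n(\Gamma)$ is not divisible by $q$.
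\end{proof}

\begin{Remark}
 For $p=2$ and $\Gamma=\Gamma(3)$ or $\Gamma_1(5)$, the group $\Aut(E)/\pm1$ acts freely on the twelve
 level structures, so that $s=1$.
 Since there are no automorphisms and $\FF_2^\times$ is trivial, (\ref{congruence}) holds for every $n\geq1$.
 Thus, there are no unit eigenvalues at all.
 On the other hand, $V_3(\Gamma)$ has a slope less than $1$.
 In view of Proposition \ref{obstruction}, this proves the proposition of the introduction.
\end{Remark}

\section{Artin--Schreier covers}
\label{sec:covers}

We now reduce the unirationality of all fiber powers to the existence of a single point.
Let $\Omega$ be an algebraic closure of the rational function field $k(\sigma)$, and consider
the cyclic extension
$$
 \Omega(t)\,\subset\,\Omega(z),\qquad z^p-z\,=\,\sigma t.
$$
We write $\wp(x)=x^p-x$.
By the fiber powers of an elliptic curve over the function field of a curve, we mean those of any model
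over an open subset of that curve.

\begin{Definition}
 An elliptic curve $E$ over $k(t)$ has a \emph{moving point} if $E(\Omega(z))\neq E(\Omega(t))$.
\end{Definition}

A moving point is defined over a finite extension of $k(\sigma)$, which need not be rational.
We first get around this by taking a trace.

\begin{Lemma}
 \label{trace}
 Assume that $E$ has a moving point, and let $K$ be the perfect closure of a rational function field $k(\varphi)$.
 Then there are a non-zero additive polynomial $B\in K[\theta]$ and a point $Q\in E(K(\theta))$,
 where $t=B(\theta)$, such that $k(t,Q)$ has transcendence degree $2$ over $k$.
\end{Lemma}

\begin{proof}
Choose $P\in E(L(z))\setminus E(L(t))$, where $L\supseteq k(\sigma)$ is the function field of a smooth projective
curve over $k$.
We take for $\varphi$ an element of $L$ that has a simple zero at one pole of $\sigma$, and no zero at the
other poles of $\sigma$.
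Then $L/k(\varphi)$ is separable.
Let $\iota_1,\ldots,\iota_d$ be its embeddings into $\overline K$, and put $\sigma_i=\iota_i(\sigma)$.

For each extension of the $\varphi$-adic valuation to $\overline K$, exactly one of the $\sigma_i$ has
negative value.
Since the Galois group permutes the $\iota_i$ transitively, every index occurs in this way.
Therefore,
\begin{equation}
 \label{independent}
 \mbox{no non-trivial $\FF_p$-linear combination of $\sigma_1,\ldots,\sigma_d$ lies in $k$.}
\end{equation}

Consider the subgroup
$$
 G\,=\,\{(t,z_1,\ldots,z_d)\,:\,z_i^p-z_i=\sigma_it\}\,\subset\,\GG_a^{d+1}
$$
over $\overline K$.
By (\ref{independent}) and Artin--Schreier theory, it is a connected $(\ZZ/p\ZZ)^d$-cover of the $t$-line.
We let ${\rm Gal}(\overline K/K)$ permute the $z_i$ as it permutes the $\iota_i$.
Then $G$ descends to a smooth connected unipotent group of dimension one over $K$, and $t$ descends to a homomorphism.
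Since $K$ is perfect, this group is $\GG_a$.
If $\theta$ is its coordinate, then $t=B(\theta)$ with $B$ additive.

Let $P_i$ be the image of $P$ under the embedding $L(z)\to\overline K(G)$ that extends $\iota_i$ and sends $z$ to $z_i$.
The sum $Q=P_1+\ldots+P_d$ is Galois invariant, that is, $Q\in E(K(\theta))$.
The automorphism $z_1\mapsto z_1+1$ moves $P_1$ and fixes the other summands.
Hence $Q\notin E(\overline K(t))$.

Suppose that $F=k(t,Q)$ is finite over $k(t)$.
The compositum $F\overline K$ is a non-trivial elementary abelian $p$-extension of $\overline K(t)$.
As $k$ is algebraically closed, the same is true of $F/k(t)$.
So $F$ contains a root of $\wp(w)=h$ for some $h\in k(t)\setminus\wp(k(t))$, and
$$
 h-\lambda t\,\in\,\wp(\overline K(t))
$$
for a non-trivial linear combination $\lambda$ of the $\sigma_i$.
After changing $h$ by an element of $\wp(k[t])$, its polynomial part involves only exponents prime to $p$.
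Looking at the pole at infinity, we see that this polynomial part equals $\lambda t$.
Thus $\lambda\in k$, contrary to (\ref{independent}).
\end{proof}

\begin{Theorem}
 \label{criterion}
 Let $E$ be an elliptic curve over $k(t)$ with a moving point, and let $A\in k[u]$ be a non-zero additive polynomial.
 Then all fiber powers of the pullback of $E$ along $t=A(u)$ are unirational.
\end{Theorem}

\begin{proof}
Let $K_n$ be the perfect closure of $k(\varphi_1,\ldots,\varphi_n)$.
Substituting $\varphi_i$ for $\varphi$ in Lemma \ref{trace}, we obtain additive polynomials $B_i(\theta_i)$
and points $Q_i$.
Over a perfect field, the ring of additive polynomials has a division algorithm on both sides.
So there are non-zero additive polynomials $D_0,\ldots,D_n\in K_n[\theta]$ with
$$
 A\circ D_0\,=\,B_1\circ D_1\,=\,\ldots\,=\,B_n\circ D_n .
$$
We set $u=D_0(\theta)$ and $\theta_i=D_i(\theta)$.
Then $(u,Q_1,\ldots,Q_n)$ is a $K_n(\theta)$-valued point of the $n$-th fiber power.

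By Lemma \ref{trace}, $\varphi_i$ is algebraic over $k(t,Q_i)$.
Hence $k(u,Q_1,\ldots,Q_n)$ has transcendence degree $n+1$, and is the function field of this fiber power.
Being finitely generated, it lies in the rational function field
$k(\varphi_1^{1/p^e},\ldots,\varphi_n^{1/p^e},\theta)$ for some $e$.
\end{proof}

\begin{Remark}
 The rationality of fiber products of additive covers is familiar from Weil descent \cite{GHS}.
 Points on abelian varieties in Artin--Schreier extensions have been studied by Pries and Ulmer \cite{PU}.
 For curves of higher genus with unboundedly many points over rational function fields, see \cite{CUV}.
\end{Remark}

\section{Two supersingular surfaces}
\label{sec:supersingular}

For $p=7$ and $p=5$ we will obtain moving points from the following computation of Picard numbers.

\begin{Theorem}
 \label{picard}
 Put $t=(z^p-z)/\sigma$.
 The relatively minimal elliptic surfaces over the $z$-line $\PP^1_\Omega$ defined by the equations below satisfy $\rho=b_2$.
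 $$\begin{array}{cllcc}
   p & & \mbox{singular fibers} & b_2 & \mbox{Mordell--Weil rank}\\
   \hline
   7 & y^2=x^3+tx+1    & {\rm III},\ 21\times{\rm I}_1 & 22 & 19\\
   5 & y^2=x^3+x-t^3-t & {\rm I}_0^*,\ 10\times{\rm I}_2,\ 10\times{\rm I}_1 & 34 & 18
 \end{array}$$
\end{Theorem}

The proof starts with two estimates for character sums.
Let $q=p^f$, let $\chi$ be the quadratic character of $\FF_q$, let $\psi$ be the standard additive character, and let
$\omega$ be the Teichm\"uller character.
We normalize the $p$-adic valuation by $v(p)=1$.
As in Ax's work \cite{Ax}, we use Stickelberger's theorem in the form
\begin{equation}
 \label{stickelberger}
 \psi(y)\,=\,\sum_{r=0}^{q-1}\gamma_r\,\omega(y)^r\quad(y\in\FF_q),\qquad v(\gamma_r)\,=\,\frac{|r|}{p-1}.
\end{equation}
Here, $0^0=1$, and $|r|$ is the sum of the digits of $r$ in base $p$.

We handle digit sums by cyclic carries, cf.\ \cite{HX}.
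Suppose that $\sum_{i=0}^{f-1}\kappa_ip^i$ is divisible by $q-1$, for some integers $\kappa_i$ indexed by $\ZZ/f\ZZ$.
Then the numbers
\begin{equation}
 \label{carries}
 c_{i-1}\,=\,\frac{1}{q-1}\sum_{l=0}^{f-1}\kappa_{i+l}\,p^l
\end{equation}
are integers, and they satisfy $\kappa_i+c_{i-1}=pc_i$.
If the $\kappa_i$ are non-negative and not all zero, then all $c_i$ are positive.

\begin{Lemma}
 \label{sum7}
 For $p=7$ and $s\in\FF_q$, the sum $\sum_{x,t\in\FF_q}\chi(x^3+tx+1)\psi(st)$ is divisible by $q$.
\end{Lemma}

\begin{proof}
For $s=0$ the sum equals $q$.
For $s\neq0$, summation over $t$ turns it into a quadratic Gauss sum times
$$
 \sum_{x\neq0}\chi(sx)\,\psi(-sx^2)\,\psi(-s/x).
$$
By (\ref{stickelberger}), it is enough to show $|r_1|+|r_2|\geq3f$ whenever
$2r_1-r_2+(q-1)/2$ is divisible by $q-1$.
If $\alpha_i$ and $\beta_i$ are the digits of $r_1$ and $r_2$, then (\ref{carries}) gives
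$$
 2\alpha_i-\beta_i+3+d_{i-1}\,=\,7d_i\quad\mbox{ with }\quad d_i\in\{0,1,2\}.
$$
Summing over $i$, we find $|r_1|+|r_2|=3f+3\sum(\alpha_i-2d_i)$.

Put $\delta_i=1$ if $d_i=2$, and $\delta_i=0$ otherwise.
If $d_i=2$ then $\alpha_i\geq5$, and if $d_i=1$ then $\alpha_i\geq2-\delta_{i-1}$.
In all cases $\alpha_i-2d_i\geq\delta_i-\delta_{i-1}$, and the right hand sides add up to zero.
\end{proof}

\begin{Lemma}
 \label{sum5}
 For $p=5$ and $a,s\in\FF_q$, the sum $\sum_{x,t\in\FF_q}\chi(x^3+ax-t^3-t)\psi(st)$ is divisible by $q$.
\end{Lemma}

\begin{proof}
After multiplying by a quadratic Gauss sum, we have to show that
$$
 \sum_{w\neq0}\ \sum_{x,t}\ \chi(w)\,\psi(wx^3)\,\psi(awx)\,\psi(-wt^3)\,\psi(-wt)\,\psi(st)
$$
has valuation at least $3f/2$.
We expand the five additive characters by (\ref{stickelberger}), with exponents $r_1,\ldots,r_5$.
A term vanishes unless the three numbers
$$
 3r_1+r_2,\qquad 3r_3+r_4+r_5,\qquad r_1+r_2+r_3+r_4+(q-1)/2
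$$
are divisible by $q-1$.
Writing $\alpha_i,\beta_i,\alpha_i',\beta_i',\varepsilon_i$ for the digits of $r_1,\ldots,r_5$, we then have
\begin{align}
 3\alpha_i+\beta_i+c_{i-1} &= 5c_i, \label{first}\\
 3\alpha'_i+\beta'_i+\varepsilon_i+c'_{i-1} &= 5c'_i, \label{second}\\
 \alpha_i+\beta_i+\alpha'_i+\beta'_i+2+d_{i-1} &= 5d_i, \label{third}
\end{align}
with $d_i\geq1$.
By (\ref{third}), the coefficient $\gamma_{r_1}\cdots\gamma_{r_5}$ has valuation
\begin{equation}
 \label{valuation}
 \frac14\sum_i(4d_i-2+\varepsilon_i),
\end{equation}
which is at least $f/2$.
If $r_1=r_2=0$ or $r_3=r_4=r_5=0$, then the sum over $x$ or over $t$ contributes a factor $q$, and we are done.
So we may assume $c_i,c_i'\geq1$ for all $i$.
By (\ref{valuation}), it remains to prove
\begin{equation}
 \label{goal}
 \sum_i\varepsilon_i\,\geq\,4\cdot\#\{i\,:\,d_i=1\}.
\end{equation}

Set $m_i=3d_i-c_i-c_i'$.
Combining (\ref{first}), (\ref{second}) and (\ref{third}), we get
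\begin{equation}
 \label{recursion}
 5m_i\,=\,m_{i-1}+6+2(\beta_i+\beta'_i)-\varepsilon_i .
\end{equation}
Since $\varepsilon_i\leq4$, the smallest $m_i$ is positive.
It follows that $m_i=1$ implies $\varepsilon_i\geq2$, with equality only if $m_{i-1}=1$ and $\beta_i=0$.
Also, $d_i=1$ forces $m_i=c_i=c'_i=1$.

Now let $j<i$ be consecutive indices with $d_j=d_i=1$, where we extend all sequences periodically.
To obtain (\ref{goal}), we show $\varepsilon_{j+1}+\ldots+\varepsilon_i\geq4$.
By (\ref{recursion}), this sum has the parity of $m_j+m_i=2$.
If it were less than $4$, then $\varepsilon_i=2$ and its other terms would vanish.
In particular, $m_{i-1}=1$ and $\beta_i=0$.
For $j<i-1$ this contradicts $\varepsilon_{i-1}=0$.
For $j=i-1$, equation (\ref{first}) becomes $3\alpha_i=4$, which is impossible as well.
\end{proof}

To pass from point counts to divisors, we use two results of Artin.
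The first is that an elliptic K3 surface with unipotent formal Brauer group has $\rho=22$ \cite[Theorem 1.7]{Artin}.
The second concerns a smooth projective family of surfaces, with smooth ${\rm Pic}^\tau$, over a connected base of
characteristic $p$: if all geometric fibers have unipotent formal Brauer group, then they all have the same
Picard number \cite[Theorem 1.1]{Artin}.

\begin{proof}[Proof of Theorem \ref{picard}]
Up to constants, the discriminants are $4t^3+27$ and $(t^2+2)^2(t^2+3)$.
As $z\mapsto t$ is \'etale over $\Aff^1$, this gives the multiplicative fibers.
The additive fiber lies over $z=\infty$, and its type is read off from the degrees of the coefficients.
Thus, the Euler numbers are $24$ and $36$, which yields $b_2$.
Once we know $\rho=b_2$, the ranks follow from the Shioda--Tate formula.

{\sc Step 1}: characteristic $7$.
Let $S$ be the K3 surface obtained by specializing $\sigma$ to an element of $\FF_q^\times$.
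The equation $z^p-z=\sigma t$ has $\sum_{i\in\FF_p}\psi(i\sigma t)$ solutions in $\FF_q$.
So by Lemma \ref{sum7}, the number of points on the affine Weierstra\ss\ surface is divisible by $q$.
The zero section over $\Aff^1$ has $q$ points, and the number of points on an additive fiber is $1$ modulo $q$.
The same applies to all extensions of $\FF_q$, whence
$$
 \#S(\FF_{q^m})\,\equiv\,1\pmod{q^m}\qquad\mbox{ for all }m\geq1.
$$
Since $b_1(S)=0$, the Frobenius eigenvalues on $H^2$ are divisible by $q$, and so they are $q$ times roots of unity.
By \cite{KM}, all slopes of $H^2_{\rm cris}(S)$ are equal to $1$.
In a family, the Newton polygon is constant on a dense open set, and so this also holds for the surface over $\Omega$.
Its formal Brauer group therefore has no $p$-divisible part \cite{AM}, that is, it is unipotent.
We conclude $\rho=22$.

{\sc Step 2}: a smooth family in characteristic $5$.
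Over the base $\Aff^1\times\GG_m$ with coordinates $(a,\sigma)$, consider the projective Weierstra\ss\ surfaces
$$
 y^2\,=\,x^3+ax-t^3-t,\qquad t=(z^5-z)/\sigma.
$$
With $u=1/z$, their equation near $z=\infty$ is $y^2=x^3+au^{12}x-u^3e(u)$, where $e(0)=\sigma^{-3}$.
This is a $D_4$-singularity for all $(a,\sigma)$.
We resolve it in the family by blowing up the singular section, and then the resulting \'etale trisection
of ordinary double points.
This gives a flat projective family $\cS$.
Let $U$ be the open subset of the base over which it is smooth.
Since $t^3+t$ has only simple zeros, $U$ contains the line $a=0$.

The fibers over $U$ are elliptic surfaces over $\PP^1$ with a section and with Euler number $36$.
Hence ${\rm Pic}^\tau$ is trivial and $b_2=34$.
Arguing as in Step 1, with Lemma \ref{sum5} in place of Lemma \ref{sum7}, we see that the eigenvalues on $H^2$ of a closed fiber are
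$q$ times roots of unity, and that all geometric fibers over $U$ have unipotent formal Brauer group.

A closed fiber with $a=0$ is dominated by the product of the curve $\eta^2=\xi^3-1$ and the cover
$w^6=t^3+t$ of the $z$-line, via $(x,y)=(w^2\xi,w^3\eta)$.
The Tate conjecture holds for products of curves over finite fields \cite{Tate66}, and thus for surfaces dominated
by them \cite[Section 5]{Tate94}.
So this fiber has $\rho=34$.
By Artin's theorem, the geometric generic fiber of $\cS$ has $\rho=34$, too.

{\sc Step 3}: specialization.
We restrict $\cS$ to the local ring of the line $a=1$.
The geometric special fiber has ten ordinary double points, and its minimal resolution is the surface in question.
After a finite base change, this family has a simultaneous resolution by a smooth and proper algebraic
space \cite{ArtinRes}.
Line bundles extend from the generic fiber, with the same intersection numbers.
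Thus, our surface has $\rho\geq34=b_2$.
\end{proof}

\begin{Remark}
 The K3 surfaces in characteristic $7$ are known.
 Special members occur in \cite[Examples 5.8]{DK}, and supersingularity of the family is shown in
 \cite[Proposition A.1]{WZ}.
 We have included a proof because the same method is needed for the surface in characteristic $5$, which has $p_g=2$.
\end{Remark}

\section{The unirational cases}
\label{sec:cases}

We can now prove (4) $\Rightarrow$ (1).
Suppose that a non-isotrivial elliptic curve over $k(u)$ is isogenous to a curve with a $\Gamma$-structure.
Then its $n$-th fiber power dominates $W_n(\Gamma)$, and hence $W_n(\Gamma')$ for all $\Gamma'\supseteq\Gamma$.
By Theorem \ref{criterion}, it is enough to obtain such a curve as an additive pullback of a curve with a moving point.

We will use two standard facts.
First, rational cyclic subgroups are not affected by quadratic twists.
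Second, if $E$ has distinct rational subgroups $C_1$, $C_2$ of prime order $\ell$, then the kernel of
$E/C_1\to E\to E/C_2$ is cyclic of order $\ell^2$.

\subsection*{Characteristics $\mathbf7$ and $\mathbf5$}

The curves $y^2=x^3+tx+1$ and $y^2=x^3+x-t^3-t$ define rational elliptic surfaces over the $t$-line.
So their rank over $\Omega(t)$ is at most $8$.
By Theorem \ref{picard}, they have moving points for $p=7$ and $p=5$, respectively.
The second curve has the $2$-torsion point $(t,0)$.
This settles $\Gamma(1)$ for $p=7$, as well as $\Gamma(1)$ and $\Gamma_0(2)$ for $p=5$.

\subsection*{Characteristic $\mathbf3$}

Consider the curve
$$
 y^2\,=\,x^3+x^2-t^2.
$$
For $x=z^2-1$ we have $x^3+x^2=(z^3-z)^2=\sigma^2t^2$.
Hence $(z^2-1,\ t\sqrt{\sigma^2-1})$ is a moving point.
After the additive pullback $t=u^3-u$, the cubic acquires the roots $(u+i)^2-1$ with $i\in\FF_3$.
This settles $\Gamma(2)$, and with it $\Gamma_0(4)$, $\Gamma_0(2)$ and $\Gamma(1)$.

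\subsection*{Characteristic $\mathbf2$}

The curve $y^2+xy=x^3+a_2x^2+a_6$ has $j$-invariant $1/a_6$.
Setting $y=xw$, its equation becomes
$$
 \wp(w)\,=\,x+a_2+a_6/x^2 .
$$
In each row of the following table, choose $c\in\Omega$ such that the last entry equals $\sigma$.
Then the given value of $x$ makes the right hand side congruent to $\sigma t$ modulo $\wp(\Omega[t])$.
So there is a solution $w\in z+\Omega[t]$, which yields a moving point.
$$\begin{array}{ccccl}
   & a_2 & a_6 & x & \sigma\\
  \hline
  E_1 & 0 & t       & c      & c^{-2}\\
  E_2 & 0 & t^3     & ct     & c+c^{-2}\\
  E_3 & t & t^4+t^3 & ct     & c+1+c^{-1}+c^{-2}\\
  E_4 & 0 & t^6+t^5 & c^2t^2 & c+c^{-2}+c^{-4}
\end{array}$$

The Hesse cubic $X^3+Y^3+Z^3=u^{-1}XYZ$ has full level $3$ structure and $1/j=(u^4+u)^3$.
The pullback of $E_2$ along $t=u^4+u$ is a quadratic twist of it.
Thus, all its subgroups of order $3$ are rational, which settles $\Gamma_0(9)$.

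The point $(t,t^2)$ lies on $E_3$.
By the duplication formula $x\mapsto x^2+a_6/x^2$, it has order $3$.
This settles $\Gamma_1(3)$, $\Gamma_0(3)$ and $\Gamma(1)$.

Finally, $X_0(5)$ has a coordinate $h$ with $j=(h^2+10h+5)^3/h$.
In characteristic $2$, the substitution $t=1/(h+1)$ gives $1/j=t^6+t^5$.
So $E_4$ has a rational subgroup of order $5$, which settles $\Gamma_0(5)$.
\medskip

All twelve pairs are now covered.
The implication (1) $\Rightarrow$ (2) is trivial, and (2) $\Rightarrow$ (3) $\Rightarrow$ (4) are
Proposition \ref{obstruction} and Theorem \ref{necessity}.
This completes the proof of the main theorem.\qed

\subsection*{Igusa curves}

The same curves also take care of $p$-power level.

\begin{Corollary}
 For $p^e\geq3$, the fiber powers of the universal elliptic curve over $\Ig(p^e)$ are all unirational over $k$
 if and only if $p^e\leq9$.
\end{Corollary}

\begin{proof}
For $p^e>11$ the Igusa curve is not rational \cite{Igusa}.
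For $p^e=11$ the fiber powers dominate the $W_n(\Gamma(1))$, and the main theorem applies.

For $p^e\leq9$, equations have been given by Ito and Liedtke \cite[Proposition 1.3]{IL}.
After changes of coordinates over $k$, they read
$$\begin{array}{cl}
  p^e & \\
  \hline
  7 & y^2=x^3+tx+1\\
  5 & y^2=x^3+x+t\\
  4 & y^2+xy=x^3+t\\
  3 & y^2=x^3+x^2+t
\end{array}$$
and the curves for $p^e=8,9$ are the pullbacks of those for $p^e=4,3$ along $t=u^p-u$.
We have treated the first curve, and a pullback of the second one.
The third is $E_1$.
For the fourth, choose $\lambda,\mu\in\Omega$ with $\lambda^3=-1/\sigma$ and $\mu^3-\lambda^2\mu=\lambda^4$.
Then $x=\lambda z+\mu$, $y=x-\lambda^2$ is a moving point, and Theorem \ref{criterion} finishes the proof.
\end{proof}

\end{document}
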